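\documentclass[10pt]{article}

\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\curl}{\mathrm{curl}}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\square$\vspace{2mm}}

\begin{document}

\begin{center}
{\Large \textbf{Steady planar flows with friction: generic finiteness\\[1mm]
and stability, uniformly in the viscosity}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{6mm}
\begin{abstract}
\noindent We consider the two-dimensional Euler equations with an arbitrarily weak
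linear friction and an arbitrarily large force. We first prove that, for an open and
dense set of forces, the steady states are finite and odd in number. On the torus, the
damped Navier-Stokes equations have exactly the same number of steady states for all
small viscosities. Next, we show that the eigenvalues of the inviscid linearization
decide nonlinear stability and instability, with constants independent of the
viscosity. Both results rest on a Morrey estimate for the gradient of the vorticity.
The inviscid statements also hold for the Stommel-Charney model and for second grade
fluids, with no smallness assumption.
\end{abstract}

\section{Introduction}

A thin layer of fluid loses momentum by friction on its bottom. The simplest model of
this effect is the planar system
\begin{equation}\label{velocity}
\partial_tu-\nu\Delta u+u\cdot\nabla u+\gamma u+\nabla\pi=F,\qquad \dv\,u=0,
\end{equation}
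where $u$ is the velocity, $\pi$ the pressure, $F$ a time-independent force, $\nu\ge0$
the viscosity and $\gamma>0$ the friction coefficient. It is a standard model of
two-dimensional turbulence. With $\nu=0$ and a Coriolis term, it is the Stommel-Charney
model of wind-driven ocean circulation. We shall work in two settings:
\begin{itemize}
\item[(T)] $\Omega=(\R/2\pi\mathbb Z)^2$, $\nu\ge0$ and $b=0$. Velocities, vorticities
and forces have zero mean.
\item[(D)] $\Omega$ is a smooth, bounded, simply connected domain, $u\cdot n=0$ on
$\partial\Omega$ and $\nu=0$. The planetary vorticity $b\in C^\infty(\bar\Omega)$ is
arbitrary.
\end{itemize}
Let $\B=\nabla^\perp\Delta^{-1}$ be the Biot-Savart operator, with the Dirichlet
Laplacian in case (D). The vorticity $q=\curl\,u+b$ satisfies
\begin{equation}\label{evolution}
\partial_tq-\nu\Delta q+u\cdot\nabla q+\gamma q=f,\qquad u=\B(q-b),
\end{equation}
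where $f=\curl\,F+\gamma b$ will also be called the force. The steady states solve
\begin{equation}\label{steady}
-\nu\Delta q+u\cdot\nabla q+\gamma q=f,\qquad u=\B(q-b).
\end{equation}

For a fixed positive viscosity, two classical theorems describe the steady states of
the Navier-Stokes equations with large data. Foias and Temam \cite{FT} deduced from the
Sard-Smale theorem \cite{Sm} that they are finite and odd in number for generic forces.
The linearization principle (see \cite{Sat}, \cite{Y}, \cite{H}) asserts that their
stability is decided by the eigenvalues of the linearized operator. Both theorems rely
on the smoothing effect of the viscosity, and they give no information when $\nu$ tends
to zero.

Much less is known for $\nu=0$. Weak solutions of (\ref{steady}) were constructed for
arbitrary data by Barcilon, Constantin and Titi \cite{BCT}. Regularity, uniqueness and
stability were studied in \cite{Wo} and \cite{Sa} under restrictions on the size of the
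data. Constantin and Ramos \cite{CR} proved that viscous steady states converge, along
subsequences, to renormalized inviscid ones, and that the dissipation of enstrophy
vanishes. The available bounds on the dimension of the attractor and on the number of
determining modes are of order $1/\nu$ (see \cite{IMT}, \cite{IT}). To our knowledge,
it has remained open whether the two classical theorems survive at $\nu=0$, and whether
the number of steady states for a generic force stays bounded as $\nu\to0$. The purpose
of this paper is to answer these questions affirmatively, for every $\gamma>0$.

The obstacle is a loss of one derivative. Linearizing (\ref{steady}) at $q$ produces the
term $\B w\cdot\nabla q$, while the usual theory of the steady transport equation
(\cite{BV87}, \cite{GT}) controls $\nabla q$ only when $\gamma$ dominates
$\|\nabla u\|_\infty$. The reason is seen on the field $u=(\lambda x_1,-\lambda x_2)$,
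for which $|x_2|^{\gamma/\lambda}$ solves $\gamma q+u\cdot\nabla q=0$. When
$\lambda\gg\gamma$, the gradient of this function is locally in $L^p$ only for $p$ close
to $1$. Such integrability is not enough, because $\B w$ is unbounded for $w\in L^p$.
However, the singularity lies along a curve, and $\B w$ has a trace on curves. We shall
prove that every steady state behaves in this way, in the sense that
\[
\int_{B_r}|\nabla q|^p\,dx\le Cr\qquad\mbox{for every ball } B_r,
\]
with $p>1$ and $C$ independent of $\nu$. This makes $w\mapsto\B w\cdot\nabla q$ compact
on $L^p$.

The idea that a steady planar flow stretches slowly on average, even when it has
hyperbolic points, is due to Lin \cite{L}. He showed that the averaged Lyapunov exponent
vanishes, and used this to prove nonlinear instability for the undamped Euler equations.
Estimates of linear growth for such flows are given in \cite{BM}. These results concern
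deterministic trajectories, and they do not give the bound above. Our proof is based on
a pointwise inequality for $|\nabla q|$ divided by the distance to the hyperbolic points,
and this inequality is stable under diffusion.

The same loss of derivative occurs for fluids of second grade. Their steady states exist
for all data (\cite{CO}, \cite{GS}, \cite{AC}), and the linearized equation was solved in
\cite{AC} under a smallness condition. Our results apply to this model as well.

The paper is organized as follows. Section 2 contains the statements, and Section 3 the
notation and the auxiliary results. In Section 4 we prove the gradient estimate and study
the linearized equation. The structure of the set of steady states is analyzed in
Section 5, and the evolution near a steady state in Section 6. The main results are
proved in Section 7. Two technical lemmas are proved in the appendix.

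\section{Statement of the main results}

A \emph{steady state} is a triple $S=(q,f,\nu)$, where $f\in C^1(\bar\Omega)$ and
$q\in L^\infty(\Omega)$ solves (\ref{steady}) in the sense of distributions. It is
\emph{inviscid} if $\nu=0$, which is always the case in (D). We denote by
$(\varphi_j)_j$ the eigenfunctions of the Laplacian and we set
\[
[G]_p=\sup_{x,\ r>0}\Big(\frac1r\int_{B_r(x)\cap\Omega}|G|^p\Big)^{1/p}.
\]
Our first result gives the regularity on which the others depend.

\begin{theorem}\label{main1}
Let $M>0$. There exist $\theta\in(0,1)$, $p\in(1,2)$, $\nu_0>0$, $m\in\mathbb N$ and $C$,
depending only on $M,\gamma,\Omega,b$, such that every steady state with
$\|f\|_{C^1}\le M$ and $\nu\le\nu_0$ satisfies
\begin{equation}\label{regularity}
\|q\|_{C^{\theta}}+[\nabla q]_p\le C.
\end{equation}
If $\nu>0$, then $\nu\|\nabla q\|_2^2\le C\nu^{(1+\theta)/2}$. Two such steady states with
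the same $f$ and $\nu$ satisfy
\begin{equation}\label{modes}
\|q-q'\|_p\le C\sum_{j\le m}|(q-q',\varphi_j)|.
\end{equation}
\end{theorem}

\begin{definition}\label{def}
A complex number $\lambda$ with $\mathrm{Re}\,\lambda>-\gamma$ is an eigenvalue of the
inviscid steady state $S$ if the equation
\begin{equation}\label{eigen}
(\lambda+\gamma)w+\dv\,(uw+q\,\B w)=0\qquad\mbox{in }\mathcal D'(\Omega)
\end{equation}
has a nonzero solution in $L^s(\Omega)$ for some $s>1$. We say that $S$ is degenerate if
$0$ is an eigenvalue. We denote by $\sigma(S)$ the supremum of $-\gamma$ and of the real
parts of the eigenvalues.
\end{definition}

\begin{theorem}\label{main2}
Let $k\ge1$, and let $\mathcal O$ be the set of forces $f\in C^k(\bar\Omega)$ which have no
degenerate inviscid steady state.\vspace{1mm}\\
$i)$ The set $\mathcal O$ is open and dense. It has full measure for every nondegenerate
Gaussian measure on $C^k(\bar\Omega)$.\vspace{1mm}\\
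$ii)$ For $\bar f\in\mathcal O$, the inviscid steady states $q_1,\dots,q_n$ are finite in
number, and $n$ is odd.\vspace{1mm}\\
$iii)$ If $\|f-\bar f\|_{C^1}+\nu$ is small enough, then $(\ref{steady})$ has exactly $n$
solutions. They converge uniformly to $q_1,\dots,q_n$, respectively, as
$(f,\nu)\to(\bar f,0)$.
\end{theorem}

Next, we consider the evolution problem. For bounded initial vorticity, equation
(\ref{evolution}) has a unique global solution which is bounded on bounded time intervals
\cite{Y63}. The distance between two steady states is defined as
$\|q-q'\|_\infty+\|f-f'\|_{C^1}+|\nu-\nu'|$.

\begin{theorem}\label{main3}
Let $\bar S=(\bar q,\bar f,0)$ be a steady state, and let $p$ be given by Theorem
$\ref{main1}$ for some $M>\|\bar f\|_{C^1}$. Given a steady state $S=(q,f,\nu)$ and
$w_0\in L^\infty(\Omega)$, let $q+w(t)$ be the solution of $(\ref{evolution})$ with data
$f$, $\nu$ and initial value $q+w_0$.\vspace{1mm}\\
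$i)$ If $\sigma(\bar S)<-\lambda<0$, there exist $\delta,C>0$ such that, for every $S$
within distance $\delta$ of $\bar S$,
\[
\|w_0\|_p\le\delta\quad\Longrightarrow\quad
\|w(t)\|_p\le Ce^{-\lambda t}\|w_0\|_p\quad\mbox{for all } t\ge0.
\]
$ii)$ If $\sigma(\bar S)>0$, there exist $\delta>0$ and a smooth function $\phi$ such that,
for every $S$ within distance $\delta$ of $\bar S$ and every $a\in(0,\delta]$, the
perturbation $w_0=a\phi$ satisfies $\sup_{t\ge0}\|\B w(t)\|_2\ge\delta$.
\end{theorem}

The choice $S=\bar S$ gives the linearization principle for the damped Euler equations.
No claim is made when $\sigma(\bar S)=0$, nor for $\nu>0$ in a domain with boundary.

Finally, let $\Omega$ be as in (D), let $\alpha,\mu>0$, and consider the second grade fluid
equations
\begin{equation}\label{grade2}
\partial_t(u-\alpha\Delta u)-\mu\Delta u+\curl(u-\alpha\Delta u)\times u+\nabla\pi=F,
\qquad\dv\,u=0.
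\end{equation}
We impose either $u=0$ on $\partial\Omega$, or the Navier-slip condition
$u\cdot n=(Du\,n)\cdot\tau=0$, where $Du$ is the symmetric gradient. In the second case we
assume that $\Omega$ is not a disk. With $q=\curl(u-\alpha\Delta u)$, $\gamma=\mu/\alpha$ and
$f=\curl\,F$, the system reads
\begin{equation}\label{grade2q}
\partial_tq+u\cdot\nabla q+\gamma q=f+\gamma\,\curl\,u,\qquad u=\B_\alpha q,
\end{equation}
where $\B_\alpha$ is the operator which recovers $u$ from $q$.

\begin{theorem}\label{main4}
For all $\alpha,\mu>0$, the inviscid statements of Theorems $\ref{main1}$, $\ref{main2}$ and
$\ref{main3}$ hold for $(\ref{grade2q})$. Here $\B$ is replaced by $\B_\alpha$, and the
right-hand side of $(\ref{eigen})$ by $\gamma\,\curl\,\B_\alpha w$.
\end{theorem}

\section{Notation, assumptions and preliminary results}

\subsection{Functional setting}

The norm of $L^s(\Omega)$ is denoted by $\|\cdot\|_s$ and the duality pairing by
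$(\cdot,\cdot)$. In case (T), the spaces of vorticities and forces consist of functions
with zero mean. The exponent $p$ always belongs to $(1,2)$, so that $W^{1,p}\subset L^2$.

The operator $\B$ is injective and bounded from $L^p$ to $W^{1,p}$, hence compact on $L^p$.
If $P$ is any compact operator on $L^p$ and $\eta>0$, there exist $C_\eta$ and $m$ such that
\begin{equation}\label{ehrling}
\|Pw\|_p\le\eta\|w\|_p+C_\eta\|\B w\|_p,\qquad
\|\B w\|_p\le\eta\|w\|_p+C_\eta\sum_{j\le m}|(w,\varphi_j)|.
\end{equation}
Indeed, a normalized sequence violating one of these inequalities would converge weakly to
zero, which contradicts compactness.

A velocity field is called \emph{admissible} if it belongs to $W^{1,p}$, is divergence free
and is tangent to the boundary. For a log-Lipschitz admissible field $u$, we denote by $Y_t$
the flow of $-u$. We denote by $X_t$ its perturbation by a planar Brownian motion $W$,
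\[
X_t(x)=x-\int_0^tu(X_\tau(x))\,d\tau+\sqrt{2\nu}\,W_t,
\]
so that $X_t=Y_t$ when $\nu=0$. For each Brownian path, $X_t$ preserves Lebesgue measure,
and the noise cancels in the difference $X_t(x)-X_t(y)$.

\subsection{Auxiliary results}

The first lemma explains the choice of the norm $[\,\cdot\,]_p$.

\begin{lemma}\label{trace}
For $v\in W^{1,p}(\Omega)$, we have
$\|\,|v|\,|G|\,\|_p\le C\,[G]_p\,\|v\|_p^{1-1/p}\,\|v\|_{W^{1,p}}^{1/p}$.
\end{lemma}
\proof By the theorem of Meyers and Ziemer \cite{MZ}, a measure $\omega$ on $\R^2$ with
$\omega(B_r)\le Ar$ for all balls satisfies
$\int|\phi|\,d\omega\le CA\|\nabla\phi\|_1$ for $\phi\in C_c^1(\R^2)$. By localization,
extension and density,
$\int_\Omega|\phi||G|^p\le C[G]_p^p\|\phi\|_{W^{1,1}}$. It remains to take $\phi=|v|^p$.\qed

We next collect the properties of the linear equation
\begin{equation}\label{linear}
\gamma z+\dv\,(uz)-\nu\Delta z=h.
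\end{equation}

\begin{lemma}\label{resolvent}
Let $u$ be admissible.\vspace{1mm}\\
$i)$ For bounded $h$, equation $(\ref{linear})$ has a unique bounded solution $R_u^\nu h$.
The operator $R_u^\nu$ extends to every $L^s$, $1\le s\le\infty$, with norm at most
$1/\gamma$. A bounded solution with $h\in L^p$ is equal to $R_u^\nu h$.\vspace{1mm}\\
$ii)$ If $u_n\rightharpoonup u$ in $W^{1,p}$, $\nu_n\to\nu$ and $h_n\to h$ in $L^s$ with
$s<\infty$, then $R_{u_n}^{\nu_n}h_n\to R_u^\nu h$ in $L^s$.\vspace{1mm}\\
$iii)$ If $u$ is Lipschitz, then $R_u^\nu h$ is the only solution in $L^s$, $1<s<\infty$, and
the adjoint of $R_u^\nu$ is $R_{-u}^\nu$.\vspace{1mm}\\
$iv)$ If $u$ is log-Lipschitz and $h\in C^1$, then $z=R_u^\nu h$ satisfies, for
$0<T\le\infty$,
\begin{equation}\label{FK}
z(x)=e^{-\gamma T}\,\E\,z(X_T(x))+\int_0^Te^{-\gamma t}\,\E\,h(X_t(x))\,dt.
\end{equation}
\end{lemma}
\proof Existence follows by smoothing $u$ and $h$. Let $z$ be a bounded solution and let
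$\beta\in C^2$ be convex. We claim that
\begin{equation}\label{renorm}
\gamma\int_\Omega z\beta'(z)\le\int_\Omega h\beta'(z),
\qquad\mbox{with equality if }\nu=0.
\end{equation}
If $\nu>0$, then $z\in H^1$ and we test with $\beta'(z)$. If $\nu=0$, the renormalization
theorem of DiPerna and Lions \cite{DL} gives
$\dv(u\beta(z))=(h-\gamma z)\beta'(z)$ in $\mathcal D'(\Omega)$. We test this identity with a
cut-off function of the distance $e$ to the boundary. The resulting error tends to zero,
because $u\cdot\nabla e$ has zero trace and therefore
$\varepsilon^{-1}\int_{\{e<\varepsilon\}}|u\cdot\nabla e|\to0$.

Inequality (\ref{renorm}) gives $\gamma\|z\|_s\le\|h\|_s$, and $i)$ follows. For Lipschitz
$u$, the same argument applies to solutions in $L^s$ and to functions $\beta$ of linear
growth. This gives the uniqueness in $iii)$. For $\nu=0$, the integral in (\ref{FK}) with
$T=\infty$ is a weak solution, which proves $iv)$ and identifies the adjoint. For $\nu>0$,
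these two facts follow from It\^o's formula and an integration by parts.

In $ii)$, by density, we may assume that $h_n=h$ is bounded. Then
$z_n=R_{u_n}^{\nu_n}h$ is uniformly bounded and converges weakly to $z=R_u^\nu h$, by
uniqueness. If $\nu>0$, the sequence is bounded in $H^1$. If $\nu=0$, then
$\gamma\|z_n\|_2^2\le(h,z_n)\to(h,z)=\gamma\|z\|_2^2$. In both cases the convergence is
strong.\qed

In the last two lemmas, and in Proposition \ref{key} below, $u$ is a divergence-free field on
a flat square torus of side at least $2\pi$. We assume that, for some $N\ge1$,
\begin{equation}\label{hyp}
\|u\|_\infty\le N,\qquad\|\nabla u\|_\infty\le N,\qquad
|\nabla u(x)-\nabla u(y)|\le N|x-y|^\theta,\qquad
0<\theta\le\min\big(\tfrac12,\tfrac{\gamma}{2N}\big),
\end{equation}
where matrices are measured in the operator norm. The constants depend on $u$ only through
$N$ and $\theta$. Nothing is assumed about the stagnation points of $u$. The first lemma says
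that only finitely many of them produce exponential growth at a prescribed rate.

\begin{lemma}\label{flow}
Let $\varepsilon>0$. There exist $C_0\ge1$, $c_0\in(0,1)$ and a set $Z$ of at most $C_0$ zeros
of $u$ with the following properties. Set $d=\min(1,\mathrm{dist}(\cdot,Z))$, and set
$\chi=|u|/d$ outside $Z$.\vspace{1mm}\\
$i)$ $\chi(x)\ge c_0$ if $0<d(x)\le c_0$.\vspace{1mm}\\
$ii)$ $\chi(Y_t(x))\le C_0e^{\varepsilon|t|}\chi(x)$ for all $x\notin Z$ and
$t\in\R$.\vspace{1mm}\\
$iii)$ For every $T>0$ there is $\delta\in(0,c_0)$ such that
$|\nabla Y_T(x)|\le C_0e^{\varepsilon T}$ whenever $x\notin Z$ and $\chi(x)\le\delta$.
\end{lemma}

\begin{lemma}\label{scale}
Let $\|f\|_{C^1}\le1$, $0<\nu\le1$ and $z=R_u^\nu f$. Then
\[
\|z\|_{C^\theta}\le C,\qquad\|\nabla z\|_\infty\le C\nu^{(\theta-1)/2},\qquad
\nu\|\nabla^2z\|_\infty\le C\nu^{\theta/2}.
\]
\end{lemma}
Both lemmas are proved in the appendix.

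\section{Steady equation}

\subsection{Regularity results for the steady equation}

The following estimate is the core of the paper.

\begin{proposition}\label{key}
Assume $(\ref{hyp})$ and let $1<p<2/(2-\theta)$. There exist $\nu_0>0$ and $C$, depending only
on $N,\theta,p,\gamma$ and the torus, such that
\[
[\nabla R_u^\nu f]_p\le C\|f\|_{C^1}\qquad\mbox{for } 0\le\nu\le\nu_0.
\]
\end{proposition}
\proof By Lemma \ref{resolvent} $ii)$ and weak lower semicontinuity, it suffices to treat
$0<\nu\le1$. Let $\|f\|_{C^1}\le1$ and $z=R_u^\nu f$. Apply Lemma \ref{flow} with
$\varepsilon=\gamma/4$, and fix $T$ so large that
\begin{equation}\label{choiceT}
\tfrac{2C_0}{c_0}\,e^{(\varepsilon-\gamma)T}\le\tfrac14,\qquad
2C_0^2\,e^{(2\varepsilon-\gamma)T}\le\tfrac12.
\end{equation}
Let $\delta$ be given by Lemma \ref{flow} $iii)$. From now on, the constants $C$ may depend on
$T$ and $\delta$. We set
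\[
\rho=d+\sqrt\nu,\qquad G=|\nabla z|/\rho,\qquad\Xi=1+\sup_{t\le T}|W_t|.
\]
The function $G$ is bounded, and $\Xi$ has finite moments. Gronwall's lemma gives
\begin{equation}\label{noise}
|X_T-Y_T|\le C\sqrt\nu\,\Xi,\qquad|\nabla X_T-\nabla Y_T|\le C\nu^{\theta/2}\Xi,\qquad
|\nabla X_t|\le e^{Nt}.
\end{equation}
Differentiating (\ref{FK}), we obtain
\begin{equation}\label{grad}
|\nabla z(x)|\le e^{-\gamma T}\,\E\,\big|\nabla X_T(x)^\top\nabla z(X_T(x))\big|+C.
\end{equation}
The proof proceeds in four steps.\vspace{2mm}

\noindent{\it Step 1. The derivative along the flow.} We have $u\cdot\nabla z=h+\nu\Delta z$,
where $h=f-\gamma z$ is bounded in $C^\theta$ by Lemma \ref{scale}. At a point of $Z$ the
left-hand side vanishes, so that $|h|=\nu|\Delta z|\le C\nu^{\theta/2}$ there. It follows that
\begin{equation}\label{stream}
|u\cdot\nabla z|\le C\rho^\theta\qquad\mbox{everywhere}.
\end{equation}

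\noindent{\it Step 2. A weighted estimate.} Let $L\ge1$, and let $x$ satisfy
$d(x)>L\sqrt\nu$. Then $d(x)\le\rho(x)\le2d(x)$. Set
\[
y=X_T(x),\qquad y_0=Y_T(x),\qquad g=\nabla z(y),\qquad J=\nabla Y_T(x).
\]
The points of $Z$ are fixed by $Y_T$, and hence $e^{-NT}d(x)\le d(y_0)\le e^{NT}d(x)$. By
(\ref{noise}),
\begin{equation}\label{rhoy}
\rho(y)\le(1+C\,\Xi/L)\,d(y_0)\le C\,\Xi\,d(x).
\end{equation}

Assume first that $\chi(x)\le\delta$. By Lemma \ref{flow}, we have $d(x)>c_0$ and
$|J|\le C_0e^{\varepsilon T}$. Since $\rho\le2$, we get
\[
|J^\top g|/\rho(x)\le\tfrac{2C_0}{c_0}\,e^{\varepsilon T}G(y).
\]

Assume next that $\chi(x)>\delta$. Since $u(y_0)=Ju(x)$, we have
$|u(y_0)|\ge e^{-NT}\delta\,d(x)$. Since $\det J=1$, we have $|J^\top g|=|J^{-1}g^\perp|$.
Decomposing $g^\perp$ along $u(y_0)$ and $u(y_0)^\perp$, we find
\begin{equation}\label{split}
|J^\top g|\le\frac{|u(x)|}{|u(y_0)|}\,|g|+e^{NT}\,\frac{|g\cdot u(y_0)|}{|u(y_0)|}.
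\end{equation}
By Lemma \ref{flow} $ii)$, the first quotient is at most $C_0e^{\varepsilon T}d(x)/d(y_0)$. By
(\ref{stream}) and (\ref{noise}),
\[
|g\cdot u(y_0)|\le C\rho(y)^\theta+C\sqrt\nu\,\Xi\,|g|.
\]
We insert these bounds and $|g|=\rho(y)G(y)$ in (\ref{split}), and we use (\ref{rhoy}). This
yields
\[
|J^\top g|/\rho(x)\le\big(C_0e^{\varepsilon T}+C\,\Xi^2/L\big)G(y)+C\,\Xi\,\rho(x)^{\theta-2}.
\]

In both cases, replacing $J$ by $\nabla X_T(x)$ adds at most $C\nu^{\theta/2}\Xi^2G(y)$.
Therefore (\ref{grad}) and (\ref{choiceT}) give
\begin{equation}\label{contraction}
G(x)\le\E\big[\Theta\,G(X_T(x))\big]+C_L\,\rho(x)^{\theta-2},\qquad
\Theta=\tfrac14+C\big(L^{-1}+\nu^{\theta/2}\big)\Xi^2.
\end{equation}
This inequality also holds when $d(x)\le L\sqrt\nu$, because Lemma \ref{scale} then gives
$G(x)\le C_L\rho(x)^{\theta-2}$.

Choose $L$ large and $\nu_0$ small, so that $\E\,\Theta\le\frac12$. The random variable $\Theta$
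does not depend on $x$, and $X_T$ preserves the measure. By Minkowski's inequality,
\[
\|G\|_p\le\tfrac12\|G\|_p+C\|d^{\,\theta-2}\|_p.
\]
The last norm is bounded, since $(2-\theta)p<2$ and $Z$ has at most $C_0$ points. Hence
\begin{equation}\label{weighted}
\|\nabla z/\rho\|_p\le C.
\end{equation}
In particular $\|\nabla z\|_p\le C$. To estimate the finite quantity
$\mathfrak m=[\nabla z]_p$, it is thus enough to consider balls $B_r=B_r(x_0)$ with $r\le r_1$,
where $r_1\le1$ is chosen in the next step.\vspace{2mm}

\noindent{\it Step 3. Balls centered at slow points.} Let $x_0\notin Z$ and
$\chi(x_0)\le\delta$. On $B_r$ we have
\[
|\nabla X_T|\le\Lambda:=C_0e^{\varepsilon T}+C\big(r_1^\theta+\nu^{\theta/2}\Xi\big).
\]
Thus $X_T(B_r)$ is contained in a ball of radius $\Lambda r$. For small $r_1$ and $\nu_0$, we
have $\E\,\Lambda^2\le2C_0^2e^{2\varepsilon T}$. From (\ref{grad}) and (\ref{choiceT}), we deduce
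that
\begin{equation}\label{slow}
r^{-1/p}\|\nabla z\|_{L^p(B_r)}\le e^{-\gamma T}\,\E\big[\Lambda^{1+1/p}\big]\,\mathfrak m+C
\le\tfrac12\mathfrak m+C.
\end{equation}

\noindent{\it Step 4. The other balls.} Let $x_0\in Z$ or $\chi(x_0)>\delta$. We claim that
\begin{equation}\label{fast}
\int_{B_r}|\nabla z|^p\le Cr.
\end{equation}
Set $\rho_0=\rho(x_0)$ and $c=\delta/(8N)$. If $r\ge c\rho_0$, then $\rho\le Cr$ on $B_r$, and
(\ref{fast}) follows from (\ref{weighted}). If $r<c\rho_0$ and $d(x_0)\le\sqrt\nu$, then
$r\le\sqrt\nu$. Since $(1-\theta)p\le1$, Lemma \ref{scale} gives
$|\nabla z|^p\le C\nu^{-1/2}$, and (\ref{fast}) follows again.

There remains the case $r<c\rho_0$ and $d(x_0)>\sqrt\nu$. Set
\[
a=\tfrac12|u(x_0)|,\qquad e=u(x_0)/|u(x_0)|,\qquad\ell=a/(2N).
\]
Then $r<c\rho_0\le\ell\le d(x_0)/4$ and $\nu\le C\ell^2$. On $B_{2\ell}=B_{2\ell}(x_0)$ we have
$u\cdot e\ge a$ and $|u|\le3a$. By elliptic regularity, $z\in W^{3,s}$ for all finite $s$.
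Differentiating the equation and using convexity, we see that $H=(1+|\nabla z|^2)^{p/2}$ satisfies
\begin{equation}\label{subsol}
u\cdot\nabla H-\nu\Delta H\le CH.
\end{equation}
Let $k$ be the solution on $\R$ of
\[
ak+\nu k'=\tfrac{a}{2r}\,\mathbf 1_{[-r,r]},\qquad k=0\ \mbox{ on }(-\infty,-r].
\]
Then $0\le k\le a/\nu$ and $\int k=1$. On $B_{2\ell}$, set $\xi=(x-x_0)\cdot e$ and
$\phi(x)=\int_\xi^\infty k$. We have $0\le\phi\le1$, $\nu|\nabla\phi|\le a$, and
\[
-u\cdot\nabla\phi-\nu\Delta\phi=(u\cdot e)\,k(\xi)+\nu k'(\xi)\ge\tfrac{a}{2r}\,\mathbf 1_{B_r}.
\]
Let $\zeta$ be a standard cut-off function, equal to $1$ on $B_\ell$ and supported in
$B_{2\ell}$. The quantities $|u\cdot\nabla\zeta|$, $\nu|\Delta\zeta|$ and
$\nu|\nabla\zeta||\nabla\phi|$ are bounded by $C(a/\ell+\nu/\ell^2)\le C$. Testing (\ref{subsol})
with $\zeta\phi$ and using (\ref{weighted}), we obtain
\[
\frac{a}{2r}\int_{B_r}H\le C\int_{B_{2\ell}}H\le C(\ell^2+\rho_0^p)\le Ca,
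\]
which proves (\ref{fast}).

Estimates (\ref{slow}) and (\ref{fast}) give $\mathfrak m\le\frac12\mathfrak m+C$, and the proof is
complete.\qed

To apply this result, we must check that steady velocities satisfy (\ref{hyp}). This follows from
the classical log-Lipschitz and Dini estimates for the Biot-Savart law.

\begin{lemma}\label{holder}
Let $M>0$. There exist $\theta>0$ and $C$ such that every steady state with $\|f\|_{C^1}\le M$
satisfies $\|q\|_{C^\theta}+\|u\|_{C^{1,\theta}}\le C$.
\end{lemma}
\proof By Lemma \ref{resolvent}, we have $q=R_u^\nu f$ and $\|q\|_\infty\le M/\gamma$. Set
$l(x,y)=\log(D/|x-y|)$, where $D$ is three times the diameter of $\Omega$. Suppose that
\begin{equation}\label{loglip}
|u(x)-u(y)|\le|x-y|\,\big(A+\kappa\,l(x,y)\big).
\end{equation}
Then $l(X_t(x),X_t(y))\ge e^{-\kappa t}l(x,y)-A/\kappa$, and (\ref{FK}) with $T=\infty$ gives
\begin{equation}\label{modulus}
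|q(x)-q(y)|\le Ce^{A/\kappa}\int_0^\infty e^{-\gamma t}\exp\big(-e^{-\kappa t}l(x,y)\big)\,dt
\le C_{A,\kappa}\;l(x,y)^{-\gamma/\kappa}.
\end{equation}
By \cite{Y63}, bounded vorticity implies (\ref{loglip}) with $A=0$ and
$\kappa=C\|q-b\|_\infty$. Hence the functions $q$ are equicontinuous. For every $\eta>0$, we may
therefore write $q-b=q'+q''$ with $\|q'\|_{C^1}\le C_\eta$ and $\|q''\|_\infty\le\eta$. For small
$\eta$, this gives (\ref{loglip}) with $\kappa=\gamma/2$ and $A\le C$.

By (\ref{modulus}), the modulus of continuity of $q$ is then $O(l^{-2})$, which is a Dini modulus.
For such a vorticity, $\|\nabla u\|_\infty\le C$ (see \cite{BV84}, \cite{K}). Finally, (\ref{FK})
gives
\[
|q(x)-q(y)|\le C\int_0^\infty e^{-\gamma t}\big(e^{t\|\nabla u\|_\infty}|x-y|\big)^\theta dt
\le C|x-y|^\theta
\]
for small $\theta$. We conclude by Schauder's estimate.\qed

\begin{proposition}\label{reg}
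Estimate $(\ref{regularity})$ holds.
\end{proposition}
\proof In case (T), Lemma \ref{holder} gives (\ref{hyp}) after decreasing $\theta$, and Proposition
\ref{key} applies. In case (D), we place $\bar\Omega$ in a large torus. We extend the stream
function in $C^{2,\theta}$, and $f$ in $C^1$, with comparable norms. The set $\bar\Omega$ is
invariant under the flow of the extended velocity. By (\ref{FK}), $q$ is the restriction to
$\Omega$ of the solution on the torus, and Proposition \ref{key} applies again.\qed

\begin{remark}\label{compact}
If $f_n\to f$ in $C^1$ and $\nu_n\to0$, then any corresponding sequence of steady states has a
subsequence which converges to an inviscid steady state. The velocities converge in $C^1$.
\end{remark}

\subsection{Linearized equation}

From now on, $M$ is fixed, $p$ and $\nu_0$ are given by Proposition \ref{reg}, and
$\|\cdot\|=\|\cdot\|_p$. For a steady state $S=(q,f,\nu)$ with $\|f\|_{C^1}\le M$ and
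$\nu\le\nu_0$, we set
\[
R_S=R_u^\nu,\qquad K_Sw=\B w\cdot\nabla q=\dv(q\,\B w).
\]
By Lemma \ref{trace} and Proposition \ref{reg},
\begin{equation}\label{K}
\|K_Sw\|\le C\,\|\B w\|^{1-1/p}\,\|w\|^{1/p},
\end{equation}
with $C$ independent of $S$. In particular, $K_S$ is compact on $L^p$.

Let $S$ be inviscid. The operator $-u\cdot\nabla$ generates the group of isometries
$U_tw=w\circ Y_t$ of $L^p$. By Lemma \ref{resolvent} $iii)$, its domain consists of the $w\in L^p$
with $\dv(uw)\in L^p$. The linearized operator is
\[
\A=-\gamma-u\cdot\nabla-K_S.
\]

\begin{proposition}\label{spectrum}
The spectrum of $\A$ in the half-plane $\mathrm{Re}\,\lambda>-\gamma$ consists of the eigenvalues of
Definition $\ref{def}$. For $\kappa>-\gamma$, finitely many of them have real part at least $\kappa$,
and they have finite multiplicity. If $P$ is the corresponding Riesz projection, then
$\|e^{t\A}(I-P)\|\le Ce^{\kappa t}$ for $t\ge0$. Finally, $S$ is degenerate if and only if the
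Fredholm operator $I+R_SK_S$, of index zero, has a nontrivial kernel in $L^p$.
\end{proposition}
\proof A compact perturbation of the generator does not change the essential growth bound of a
semigroup. For $e^{t\A}$, this bound is therefore at most $-\gamma$. The spectral decomposition and
the estimate are standard consequences (see \cite{EN}, Sections IV.2 and V.3).

It remains to show that a solution $w\in L^s$ of (\ref{eigen}), with $1<s<p$, belongs to $L^p$. By
H\"older's inequality, $[\nabla q]_s<\infty$, so that $K_S$ is also compact on $L^s$. Equation
(\ref{eigen}) means that $w$ lies in the kernel of $I+(\lambda+\gamma+u\cdot\nabla)^{-1}K_S$. This
operator has index zero on both $L^s$ and $L^p$. Its kernel in $L^p$ is contained in its kernel in
$L^s$. Since $L^p$ is dense in $L^s$, its cokernel in $L^s$ has at most the dimension of its cokernel
in $L^p$. The two kernels therefore coincide.\qed

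\section{Analysis of the set of steady states}

\subsection{Lipschitz estimates}

Let $S=(q,f,\nu)$ and $S'=(q',f',\nu)$ be steady states with the same viscosity. Subtracting their
equations, we see that $w=q-q'$ satisfies
\begin{equation}\label{difference}
w+R_SK_{S'}w=R_S(f-f').
\end{equation}
We do not claim that the operators in (\ref{difference}) depend continuously on $S$ and $S'$ in
norm. The following weaker property will be sufficient.

\begin{lemma}\label{weak}
Let $S_n$ converge to an inviscid steady state $S$, and let $w_n\rightharpoonup w$ in $L^p$. Then
$R_{S_n}w_n\rightharpoonup R_Sw$ and $K_{S_n}w_n\rightharpoonup K_Sw$ in $L^p$. If $w=0$, then
$\|K_{S_n}w_n\|\to0$.
\end{lemma}
\proof The adjoints of $R_{S_n}$ converge strongly, by Lemma \ref{resolvent}. The sequence
$K_{S_n}w_n=\dv(q_n\B w_n)$ converges in the sense of distributions, and it is bounded by (\ref{K}).
The last assertion follows from (\ref{K}) and the compactness of $\B$.\qed

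\begin{proposition}\label{lipschitz}
Let $\bar S$ be inviscid, let $E$ be a finite-dimensional space of $C^1$ forces, and let
$\Pi:L^p\to\R^m$ be linear and continuous. Assume that $(w,e)=(0,0)$ is the only solution in
$L^p\times E$ of
\begin{equation}\label{injective}
w+R_{\bar S}K_{\bar S}w=R_{\bar S}e,\qquad\Pi w=0.
\end{equation}
Then $\bar S$ has a neighborhood $\mathcal N$ such that, for $S,S'\in\mathcal N$ and
$(w,e)\in L^p\times E$,
\begin{equation}\label{lip}
w+R_SK_{S'}w=R_Se\quad\Longrightarrow\quad\|w\|+\|e\|\le C|\Pi w|.
\end{equation}
\end{proposition}
\proof Otherwise there exist $S_n,S_n'\to\bar S$ and solutions $(w_n,e_n)$ with $\|w_n\|+\|e_n\|=1$
and $\Pi w_n\to0$. Along a subsequence, $w_n\rightharpoonup w$ and $e_n\to e$. By Lemma \ref{weak},
the pair $(w,e)$ solves (\ref{injective}), so it vanishes. The same lemma then shows that
$w_n=R_{S_n}(e_n-K_{S_n'}w_n)$ tends to zero in norm, a contradiction.\qed

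\begin{remark}\label{isolated}
If $\bar S$ is not degenerate, we may take $E=\{0\}$ and $\Pi=0$. Then no inviscid state in
$\mathcal N$ is degenerate. By $(\ref{difference})$, the set $\mathcal N$ contains at most one steady
state for each pair $(f,\nu)$.
\end{remark}

\subsection{Degenerate forces}

Let $\mathcal F=C^k(\bar\Omega)$. Let $\Sigma$ be the set of pairs
$(q,f)\in C(\bar\Omega)\times\mathcal F$ which are degenerate inviscid steady states. By Remarks
\ref{compact} and \ref{isolated}, $\Sigma$ is closed and the projection $\varpi:\Sigma\to\mathcal F$
is proper. The next result takes the place of the Sard-Smale theorem. As in \cite{Sm}, we reduce to
finite dimension, but we use the area formula instead of the implicit function theorem.

\begin{proposition}\label{sard}
Let $\mathcal F_0$ be a dense subspace of $\mathcal F$ and let $\bar S\in\Sigma$. There exist a closed
neighborhood $\mathcal N$ of $\bar S$ in $\Sigma$ and a nontrivial finite-dimensional space
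$E\subset\mathcal F_0$ such that $\varpi(\mathcal N)$ meets every translate of $E$ in a set of
Lebesgue measure zero.
\end{proposition}
\proof Choose $M>\|\bar f\|_{C^1}$, and let $m\ge1$ be the dimension of the kernel of
$I+R_{\bar S}K_{\bar S}$. The operator $R_{\bar S}$ is injective and its range contains the smooth
functions. Hence $R_{\bar S}\mathcal F_0$ is dense in $L^p$. We can thus choose $E\subset\mathcal F_0$,
of dimension $m$, such that $R_{\bar S}E$ is a complement of the range of $I+R_{\bar S}K_{\bar S}$. Let
$\Pi:L^p\to\R^m$ be injective on the kernel. Proposition \ref{lipschitz} applies, and we take for
$\mathcal N$ a closed neighborhood in $\Sigma$ on which (\ref{lip}) holds.

Fix $f_0\in\mathcal F$ and set
\[
D=\{\Pi q\mid(q,f)\in\mathcal N,\ f\in f_0+E\}\subset\R^m.
\]
This set is $\sigma$-compact, because $\varpi$ is proper. By (\ref{difference}) and (\ref{lip}), both
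$q\in L^p$ and $f$ are Lipschitz functions of $\xi=\Pi q\in D$. Write $f=f_0+\Psi(\xi)$, and extend
$\Psi$ to a Lipschitz map from $\R^m$ to $E$. We must prove that $\Psi(D)$ is negligible. By
Rademacher's theorem and the area formula, it suffices to show that $\nabla\Psi(\xi)$ is singular at
every density point $\xi$ of $D$ at which $\Psi$ is differentiable.

Let $S=(q,f)$ correspond to such a point. Since $S$ is degenerate, there exists $w^*\ne0$ with
$w^*+R_SK_Sw^*=0$. By (\ref{lip}), the vector $\xi^*=\Pi w^*$ is nonzero. Since $\xi$ is a density
point, $D$ contains points $\xi_n=\xi+t_n\xi^*+o(t_n)$ with $t_n\downarrow0$. Let $S_n=(q_n,f_n)$ be
the corresponding states. Then $S_n\to S$, by (\ref{lip}) and the bound in $C^\theta$. Moreover, along
a subsequence,
\[
(q_n-q)/t_n\rightharpoonup w\ \mbox{ in }L^p,\qquad
(f_n-f)/t_n\to e=\nabla\Psi(\xi)\,\xi^*.
\]
Passing to the limit in (\ref{difference}) with Lemma \ref{weak}, we obtain $w+R_SK_Sw=R_Se$ and
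$\Pi w=\xi^*$. We finally apply (\ref{lip}) to the pair $(w-w^*,e)$, and conclude that $e=0$.\qed

\subsection{Leray-Schauder index}

Consider the mapping
\[
\Phi_{f,\nu}:L^p\longrightarrow L^p,\qquad\Phi_{f,\nu}(q)=R^\nu_{\B(q-b)}f.
\]
Its values are bounded by $\|f\|_\infty/\gamma$, and its fixed points are the steady states. By Lemma
\ref{resolvent} $ii)$, it is continuous and compact, jointly in $(q,f,\nu)$.

\begin{proposition}\label{index}
The degree of $I-\Phi_{f,\nu}$ on a large ball is $1$. An inviscid steady state which is not degenerate
is an isolated fixed point of $\Phi_{f,0}$, with index $\pm1$.
\end{proposition}
\proof The first assertion follows from the boundedness of the range. Let $S=(q,f,0)$ be a steady state
and let $w\in L^p$. The bounded function $z=\Phi_{f,0}(q+w)-q$ solves
$\gamma z+\dv((u+\B w)z)=-K_Sw$. Hence
\[
\Phi_{f,0}(q+w)-q=-R^0_{u+\B w}K_Sw.
\]
As $w\to0$, the operators $R^0_{u+\B w}$ converge strongly to $R_S$. Since $K_S$ is compact,
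$R^0_{u+\B w}K_S$ converges to $R_SK_S$ in norm. Thus $\Phi_{f,0}$ is Fr\'echet differentiable at $q$,
with derivative $-R_SK_S$. If $S$ is not degenerate, then $I+R_SK_S$ is invertible, and the
Leray-Schauder index formula gives the result.\qed

\section{Evolution equation}

Let $S$, $w_0$ and $w(t)$ be as in Theorem \ref{main3}. Then
\[
\partial_tw+v\cdot\nabla w-\nu\Delta w+\gamma w=-K_Sw,\qquad v=u+\B w.
\]
The field $v$ is admissible and log-Lipschitz. Let $V(t,\tau)$ be the solution operator of
$\partial_t+v\cdot\nabla-\nu\Delta$. It is a contraction on every $L^s$, and
\begin{equation}\label{duhamel}
w(t)=e^{-\gamma t}V(t,0)w_0-\int_0^te^{-\gamma(t-\tau)}V(t,\tau)K_Sw(\tau)\,d\tau.
\end{equation}
By (\ref{K}) and Young's inequality, $\|K_Sw\|\le\eta\|w\|+C_\eta\|\B w\|$ for every $\eta>0$. Gronwall's
lemma then gives, for every $\gamma'\in(0,\gamma)$,
\begin{equation}\label{energy}
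\|w(t)\|\le e^{Ct}\|w_0\|,\qquad
\|w(t)\|\le e^{-\gamma't}\|w_0\|+C_{\gamma'}\int_0^te^{-\gamma'(t-\tau)}\|\B w(\tau)\|\,d\tau.
\end{equation}
The constants do not depend on $S$ or on $\|w_0\|_\infty$. In view of the second inequality, it is enough
to compare the velocity with that of the linearized flow.

\begin{proposition}\label{compare}
Let $\A$ be the linearized operator of an inviscid steady state $\bar S$. Let $T,\eta>0$, and let $P$ be a
compact operator on $L^p$. There exists $\delta>0$ such that, if $S$ is within distance $\delta$ of $\bar S$
and $\|w_0\|\le\delta$, then
\[
\big\|P\big(w(T)-e^{T\A}w_0\big)\big\|+\int_0^T\big\|\B\big(w(t)-e^{t\A}w_0\big)\big\|\,dt\le\eta\|w_0\|.
\]
\end{proposition}
\proof Suppose that the inequality fails for some $S_n\to\bar S$ and some solutions $w_n$ with
$\|w_n(0)\|\to0$. By (\ref{energy}), the functions $\hat w_n=w_n/\|w_n(0)\|$ are bounded in
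$L^\infty(0,T;L^p)$, and the velocities $v_n$ converge to $\bar u$ in $L^\infty(0,T;L^2)$.\vspace{2mm}

\noindent{\it Step 1. Convergence of the adjoint propagators.} Fix $t\le T$ and $\phi\in C^1$. The function
$\psi(\tau)=U_{t-\tau}^*\phi$ is of class $C^1$. The difference $z_n(\tau)=V_n(t,\tau)^*\phi-\psi(\tau)$
vanishes at $\tau=t$ and solves
\[
-\partial_\tau z_n-v_n\cdot\nabla z_n-\nu_n\Delta z_n=(v_n-\bar u)\cdot\nabla\psi+\nu_n\Delta\psi.
\]
The energy estimate gives
$\|z_n(\tau)\|_2\le C(\|v_n-\bar u\|_{L^\infty(0,T;L^2)}+\sqrt{\nu_n})\to0$. Since
$|z_n|\le2\|\phi\|_\infty$, the convergence also holds in $L^{p'}$. By density,
$V_n(t,\tau)^*\to U_{t-\tau}^*$ strongly on $L^{p'}$.\vspace{2mm}

\noindent{\it Step 2. Passage to the limit.} Along a subsequence, $\hat w_n(0)\rightharpoonup\hat w_0$ in
$L^p$, and $K_{S_n}\hat w_n$ converges weakly-$*$ in $L^\infty(0,T;L^p)$ to some $h$. By (\ref{duhamel}) and
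Step 1, for every $t$,
\[
\hat w_n(t)\rightharpoonup\hat w(t):=e^{-\gamma t}U_t\hat w_0
-\int_0^te^{-\gamma(t-\tau)}U_{t-\tau}h(\tau)\,d\tau.
\]
Lemma \ref{weak} shows that $h=K_{\bar S}\hat w$, and hence $\hat w(t)=e^{t\A}\hat w_0$. Therefore
$\hat w_n(t)-e^{t\A}\hat w_n(0)\rightharpoonup0$ for every $t$. Since $P$ and $\B$ are compact, dominated
convergence gives a contradiction.\qed

\section{Proof of the main results}

\noindent{\bf Proof of Theorem \ref{main1}.} Estimate (\ref{regularity}) is Proposition \ref{reg}. By Lemma
\ref{scale}, and since $2-p<1$,
\[
\nu\|\nabla q\|_2^2\le\nu\|\nabla q\|_\infty^{2-p}\|\nabla q\|_p^p\le C\nu^{(1+\theta)/2}.
\]
For two steady states with the same data, (\ref{difference}) and (\ref{K}) give
$\|q-q'\|\le C\|\B(q-q')\|$. The second inequality in (\ref{ehrling}) then yields (\ref{modes}).\qed

\noindent{\bf Proof of Theorem \ref{main2}.} The complement of $\mathcal O$ is $\varpi(\Sigma)$, which is
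closed because $\varpi$ is proper. Since $\Sigma$ is separable, it is covered by countably many of the
neighborhoods $\mathcal N$ of Proposition \ref{sard}. Each set $\varpi(\mathcal N)$ is closed and has empty
interior. By Baire's theorem, $\mathcal O$ is dense.

Let $\mathbb P$ be a nondegenerate Gaussian measure on $\mathcal F$. Its Cameron-Martin space is dense, and we
take it as $\mathcal F_0$. By Fubini's theorem, $\int_E\mathbb P(\varpi(\mathcal N)-e)\,de=0$. Translations by
elements of $E$ preserve the $\mathbb P$-null sets, so that $\mathbb P(\varpi(\mathcal N))=0$. This proves $i)$.

Let $\bar f\in\mathcal O$. Its inviscid steady states are isolated and form a compact set, so they are finite in
number. By Proposition \ref{index}, their indices are $\pm1$ and add up to $1$. This proves $ii)$.

Choose disjoint balls in $L^p$ around $q_1,\dots,q_n$. By homotopy invariance of the degree, each of them
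contains a steady state for all $(f,\nu)$ near $(\bar f,0)$. On the other hand, by Remark \ref{compact}, all
steady states for such data lie in the union of $n$ arbitrarily small neighborhoods of the states
$(q_i,\bar f,0)$. By Remark \ref{isolated}, each of these neighborhoods contains at most one of them. This proves
$iii)$.\qed

\noindent{\bf Proof of Theorem \ref{main3}.}\vspace{1mm}

\noindent{\it Step 1. Stability.} Choose $\lambda<\lambda'<\gamma'<\gamma$ with $\sigma(\bar S)<-\lambda'$. By
Proposition \ref{spectrum}, $\|e^{t\A}\|\le Ce^{-\lambda't}$. Combining (\ref{energy}) with Proposition
\ref{compare}, we get
\[
\|w(T)\|\le C\big(e^{-\lambda'T}+\eta\big)\|w_0\|,
\]
where $C$ is independent of $T$ and $\eta$. We choose $T$ large, and then $\eta$ small, so that the right-hand side
is at most $e^{-\lambda T}\|w_0\|$. This estimate can be iterated. The first inequality in (\ref{energy}) covers the
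intermediate times.\vspace{2mm}

\noindent{\it Step 2. Instability.} We use the classical argument of the invariant cone. Let $P$ be the Riesz
projection on the eigenvalues with positive real part. It is a nonzero real operator of finite rank. By Proposition
\ref{spectrum}, there exists $\kappa>0$ such that
\[
\|e^{t\A}(I-P)\|\le Ce^{\kappa t},\qquad\|e^{-t\A}P\|\le Ce^{-2\kappa t}\qquad\mbox{for }t\ge0.
\]
Set $\beta=\|e^{T\A}Pw_0\|$. Then $\beta\ge ce^{2\kappa T}\|Pw_0\|$, and
$\|e^{t\A}w_0\|\le C(\beta+e^{\kappa T}\|w_0\|)$ for $0\le t\le T$. We use (\ref{energy}) and Proposition
\ref{compare} with $\eta=1$, and we denote by $\delta_1$ the constant given by that proposition. For $S$ within
distance $\delta_1$ of $\bar S$ and $\|w_0\|\le\delta_1$, we obtain
\[
\|w(T)\|\le C_1\big(\beta+e^{\kappa T}\|w_0\|\big),\qquad\|Pw(T)\|\ge\beta-\|w_0\|,
\]
where $C_1\ge1$ does not depend on $T$. Consider the cone
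\[
\mathcal C=\{w\in L^p\mid\|w\|\le4C_1\|Pw\|\}.
\]
Fix $T$ so large that $\beta\ge2e^{\kappa T}\|w_0\|$ and $\beta\ge4\|Pw_0\|$ for all $w_0\in\mathcal C$. For
$w_0\in\mathcal C$ with $\|w_0\|\le\delta_1$, we then have
\[
\|Pw(T)\|\ge\tfrac12\beta\ge2\|Pw_0\|,\qquad\|w(T)\|\le2C_1\beta\le4C_1\|Pw(T)\|.
\]
Thus $w(jT)$ stays in $\mathcal C$, and $\|Pw(jT)\|$ at least doubles at each step, until $\|w(jT)\|>\delta_1$. By the
first inequality in (\ref{ehrling}), we have $\|w\|\le C\|\B w\|\le C\|\B w\|_2$ on $\mathcal C$. Finally,
$\mathcal C$ has nonempty interior, and so it contains a nonzero smooth function $\phi$. Assertion $ii)$ follows.\qed

\noindent{\bf Proof of Theorem \ref{main4}.} We have $\B_\alpha q=\nabla^\perp\psi$, where
$\Delta\psi-\alpha\Delta^2\psi=q$ in $\Omega$ and $\psi=0$ on $\partial\Omega$. The second boundary condition is
$\partial_n\psi=0$ in the no-slip case. In the Navier-slip case it is $\Delta\psi=2\varkappa\,\partial_n\psi$, where
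$\varkappa$ is the curvature (see \cite{BR}, \cite{AC}). The associated quadratic form is
$\|u\|_2^2+2\alpha\|Du\|_2^2$. By elliptic regularity, $\B_\alpha$ is injective and bounded from $L^s$ to $W^{3,s}$, for
$1<s<\infty$.\vspace{2mm}

\noindent{\it Step 1. Regularity.} We begin with the usual a priori estimates (\cite{CO}, \cite{AC}). Testing the steady
equation with $\psi$ gives $2\mu\|Du\|_2^2=-(f,\psi)$. Korn's inequality is valid under our assumption on $\Omega$, and
it yields $\|u\|_{H^1}\le C\|f\|_2$. Since $q=R_u^0(f+\gamma\,\curl\,u)$, we successively bound
\[
q\mbox{ in }L^2,\qquad u\mbox{ in }H^3,\qquad q\mbox{ in }L^\infty,\qquad u\mbox{ in }C^{2,1/2}.
\]
The right-hand side $f+\gamma\,\curl\,u$ is therefore bounded in $C^1$. Formula (\ref{FK}) and the proof of Proposition
\ref{reg} give (\ref{regularity}).\vspace{2mm}

\noindent{\it Step 2. Linearization.} We now set
$K_Sw=\B_\alpha w\cdot\nabla q-\gamma\,\curl\,\B_\alpha w$. By interpolation,
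\[
\|\curl\,\B_\alpha w\|\le C\|\B_\alpha w\|^{2/3}\|w\|^{1/3}.
\]
Since $1-1/p<2/3$, inequality (\ref{K}) still holds. So do (\ref{ehrling}), (\ref{difference}) and Lemma \ref{weak}.
Global solutions of (\ref{grade2}) in $H^3$ exist and are unique (\cite{CO}, \cite{BR}). They satisfy (\ref{duhamel}), and
$q$ remains bounded on bounded time intervals if it is bounded initially. Propositions \ref{spectrum}, \ref{lipschitz},
\ref{sard} and \ref{compare} use nothing else about the model, and their proofs are unchanged.\vspace{2mm}

\noindent{\it Step 3. Degree.} We replace $\Phi_{f,0}$ by
$q\mapsto R^0_{\B_\alpha q}(f+\gamma\,\curl\,\B_\alpha q)$. This mapping is continuous and compact on $L^p$. It has values
in $L^\infty$, because $W^{2,p}\subset L^\infty$. Its derivative at a fixed point is $-R_SK_S$, as in Proposition
\ref{index}. By Step 1, the fixed points remain bounded along the homotopy $tf$, $0\le t\le1$. For $f=0$, the only fixed
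point is $q=0$. It is not degenerate, since $w=\curl\,\B_\alpha w$ implies $D\B_\alpha w=0$ and hence $w=0$. The total degree
is thus $\pm1$, and the proofs of the three theorems apply.\qed

\appendix
\section{Appendix}

\noindent{\bf Proof of Lemma \ref{flow}.}\vspace{1mm}

\noindent{\it Step 1. The set $Z$.} Let $a=\varepsilon/3$, and let $Z$ be the set of zeros of $u$ at which
$\det\nabla u\le-a^2$. At such a point $x_*$, the singular values of $\nabla u$ are at least $2c$, where $c=a^2/(2N)$. Choose
$r_0\le1/4$ with $N(2r_0)^\theta\le c$. Then
\[
|u(x)|\ge c\,|x-x_*|\qquad\mbox{for }|x-x_*|\le2r_0.
\]
The points of $Z$ are thus more than $2r_0$ apart, which bounds their number. Assertion $i)$ holds with $c_0=\min(c,r_0)$. Set
$\mathcal U=\{d<r_0\}$. We have $|u|\ge cr_0$ on $\partial\mathcal U$, and $\chi\le N$ everywhere outside $Z$.

For $\delta_0\in(0,cr_0)$ small enough,
\begin{equation}\label{det}
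x\notin\mathcal U\ \mbox{ and }\ |u(x)|\le\delta_0\quad\Longrightarrow\quad\det\nabla u(x)\ge-4a^2.
\end{equation}
Indeed, suppose that $|u(x)|\le\delta_0$ and $\det\nabla u(x)<-4a^2$. The inverse function theorem, with the modulus of
continuity in (\ref{hyp}), provides a zero of $u$ within distance $C\delta_0$ of $x$. For small $\delta_0$, this zero belongs to
$Z$ and $x\in\mathcal U$.\vspace{2mm}

\noindent{\it Step 2. Slow orbits.} Consider an orbit which starts at $x\notin\mathcal U$ and satisfies $|u|\le\delta_0$ between
the times $0$ and $t$. It cannot cross $\partial\mathcal U$. We claim that, if $\delta_0$ is small enough,
\begin{equation}\label{sloworbit}
|\nabla Y_t(x)|\le C_1e^{\varepsilon|t|}.
\end{equation}
A traceless matrix $A$ satisfies $A^2=-(\det A)I$. If moreover $|A|\le N$ and $\det A\ge-4a^2$, then
$|e^{\tau A}|\le(1+N|\tau|)e^{2a|\tau|}$. Fix $\tau>0$ with $2(1+N\tau)\le e^{a\tau}$, so that
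$|e^{\pm\tau A}|\le\frac12e^{\varepsilon\tau}$. By (\ref{det}), this applies to $A=\nabla u$ at every point of the orbit.

During a time $\tau$, the matrix $\nabla u$ varies along the orbit by at most $N(\delta_0\tau)^\theta$. The differential of the flow
over this time therefore differs from $e^{\pm\tau A}$ by at most $N(\delta_0\tau)^\theta\tau e^{N\tau}$. This is less than $\frac12$
for small $\delta_0$, and the differential then has norm at most $e^{\varepsilon\tau}$. Multiplying these bounds, we obtain
(\ref{sloworbit}) with $C_1=e^{N\tau}$.\vspace{2mm}

\noindent{\it Step 3. Conclusion.} If $x\in\mathcal U\setminus Z$ or $|u(x)|\ge\delta_0$, then $\chi(x)\ge\min(c,\delta_0)$, and $ii)$
follows from $\chi\le N$. Otherwise, we use (\ref{sloworbit}) and the identity $u(Y_t(x))=\nabla Y_t(x)u(x)$. If the speed stays below
$\delta_0$ up to time $t$, then $Y_t(x)\notin\mathcal U$ and
\[
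\chi(Y_t(x))\le r_0^{-1}C_1e^{\varepsilon|t|}|u(x)|.
\]
If the speed reaches $\delta_0$, then $\delta_0\le C_1e^{\varepsilon|t|}|u(x)|$, and thus
\[
\chi(Y_t(x))\le N\le N\delta_0^{-1}C_1e^{\varepsilon|t|}|u(x)|.
\]
Since $|u|\le\chi$, assertion $ii)$ follows in both cases.

Finally, let $\delta=\min(c_0/2,\delta_0e^{-NT})$. If $\chi(x)\le\delta$, then $x\notin\mathcal U$ and $|u(Y_t(x))|\le\delta_0$ for
$0\le t\le T$. Assertion $iii)$ follows from (\ref{sloworbit}).\qed

\noindent{\bf Proof of Lemma \ref{scale}.} Since $\theta N\le\gamma/2$, formula (\ref{FK}) gives
\[
|z(x)-z(y)|\le C\int_0^\infty e^{-\gamma t}\big(e^{Nt}|x-y|\big)^\theta\,dt\le C|x-y|^\theta.
\]
Hence $z$ and $h=f-\gamma z$ are bounded in $C^\theta$. By elliptic regularity, $z\in C^{2,\theta}$.

Let $x(t)$ be any orbit of $u$. For $-1\le t\le0$ and $|y|\le2$, set
\[
\hat z(t,y)=z(x(t)+\sqrt\nu\,y),\qquad\hat h(t,y)=h(x(t)+\sqrt\nu\,y),\qquad
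\hat u(t,y)=\frac{u(x(t)+\sqrt\nu\,y)-u(x(t))}{\sqrt\nu}.
\]
Then $\partial_t\hat z+\hat u\cdot\nabla\hat z-\Delta\hat z=\hat h$. The drift $\hat u$ is divergence free and bounded in $C^1(B_2)$,
uniformly in $t$ and $\nu$. The H\"older seminorms of $\hat z$ and $\hat h$ in $y$ are $O(\nu^{\theta/2})$.

Let $\phi\in C_c^\infty(B_2)$ have integral one, and set $c(t)=\int\hat z\phi\,dy$. Then $|\hat z-c|\le C\nu^{\theta/2}$ and
\[
c'(t)=\int\hat h\phi\,dy+\int(\hat z-c)(\Delta\phi+\hat u\cdot\nabla\phi)\,dy.
\]
Consequently, $\|\hat h(t)-c'(t)\|_{C^\theta(B_2)}\le C\nu^{\theta/2}$. We apply to $\hat z-c$ the interior parabolic Schauder estimate of
Brandt \cite{B}, which requires H\"older continuity of the coefficients and of the right-hand side in the space variable only. It gives
\[
|\nabla\hat z(0,0)|+|\nabla^2\hat z(0,0)|\le C\nu^{\theta/2}.
\]
Since $x(0)$ is arbitrary, the lemma follows by scaling back.\qed

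\end{document}
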